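\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{rem}[df]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lm}[df]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Failure of the Rabinowitz Minimal Period Conjecture\\ for Smooth Convex Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $n\ge3$ and $T>0$ we construct a smooth, strictly convex, superquadratic Hamiltonian on $\R^{2n}$ with no periodic solution of minimal period $T$. Its Hessian is positive definite except at the origin and on a single circle. Thus the Rabinowitz conjecture fails in the convex class, and the definiteness hypothesis in the theorem of Ekeland and Hofer cannot be dropped. Periodic solutions are excluded by the method of Yorke type period estimates.
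\end{abstract}

\section{Introduction}
By a theorem of Yorke \cite{Y}, a Euclidean vector field with Lipschitz constant $L$ has no nonconstant periodic solution of period less than $2\pi/L$. Busenberg, Fisher and Martelli \cite{BFM} proved this by applying Wirtinger's inequality to the difference between a solution and its time shift, which has zero mean. Robinson and Vidal-L\'opez \cite{RV}, and then \'Cwiszewski and Klinikowski \cite{CK}, extended the argument to equations $\dot z=Az+f(z)$ with a large linear part. They split the phase space in two, use the zero mean on the part where $A$ is slow, and invert $I-e^{TA}$ on the other part. We apply this scheme to the Hamiltonian system
\begin{equation}\label{HS}
\dot z=i\nabla H(z),\qquad z\in\C^n=\R^{2n}.
\end{equation}
Consider the following conditions:
\begin{itemize}
\item[$(H_1)$] $H$ is of class $C^1$ and $H\ge0$;
\item[$(H_2)$] $H(z)=o(|z|^2)$ as $z\to0$;
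\item[$(H_3)$] there is $\mu>2$ such that $0<\mu H(z)\le z\cdot\nabla H(z)$ for all large $|z|$.
\end{itemize}
Rabinowitz \cite{R} proved that under these conditions \eqref{HS} has a nonconstant $T$-periodic solution for every $T>0$. He conjectured that there is always one whose \emph{minimal} period is $T$.

The positive results on \eqref{HS} rest on convexity. After the work of Ambrosetti and Mancini \cite{AM}, Ekeland and Hofer \cite{EH} proved the conjecture when $H\in C^2$ and $\nabla^2H(z)$ is positive definite for $z\ne0$. Dong and Long \cite{DL} (see also \cite[Chapter 13]{L}) showed that it suffices for the Hessian to be semidefinite along the minimax solution, with a positive definite time average. For a general convex $H\in C^2$, the so-called semipositive case, Fei, Kim and Wang \cite{FKW} obtained a $T$-periodic solution of minimal period at least $T/(2n)$. Zhang \cite{Z1} proved the conjecture for even semipositive $H$. Reversible systems are treated by Zhang \cite{Z2} and, recently, Zhou \cite{Zh}. These works leave open whether the conjecture holds for all convex Hamiltonians. We show that it does not.

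Two features make the convex case delicate. If a convex $H$ is approximated by Hamiltonians covered by \cite{EH}, the resulting solutions may converge to a multiply covered orbit, so approximation does not prove the conjecture. On the other hand, a counterexample requires control of all $T$-periodic solutions, and the modifications used to build it must keep the Hessian nonnegative.

Our control comes from Yorke's estimate in a rotating frame, which is recalled in Section 2.

\begin{prop}\label{yorke}
Let $A$ be a real $N\times N$ matrix with $e^{TA}=I$, and let $B\subset\R^N$ be invariant under $e^{tA}$. Suppose that $f:B\to\R^N$ commutes with $e^{tA}$ and has Lipschitz constant $L<2\pi/T$. Then every $T$-periodic solution of $\dot z=Az+f(z)$ in $B$ has the form $e^{tA}z_0$ with $f(z_0)=0$.
\end{prop}

We use it on the resonant coordinates. Each time there remains at most one further coordinate, which solves $\dot\xi=i\omega\xi$ and must vanish when $1-e^{iT\omega}\ne0$.

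Write $z=(z_1,z')$ and let $\ell=\{z'=0\}$ be the first coordinate axis. We say that $H$ has \emph{property $(C)$} if it is of class $C^\infty$, satisfies $(H_1)$--$(H_3)$, and has a positive definite Hessian everywhere except at the origin and on one circle in $\ell$. Such a function is strictly convex. In Sections 3--5 we prove the following intermediate result.

\begin{thm}\label{cyl}
Let $n\ge3$. There is $H$ with property $(C)$ whose solutions of minimal period $2\pi$ fill $n$ disjoint cylinders $\Sigma_0,\dots,\Sigma_{n-1}$ such that:
\begin{itemize}
\item[\rm(i)] $\Sigma_j$ is a continuous family of orbits, one on each level $H=e$ with $e_j^-\le e<e_j^+$. They miss $\ell$ and converge to a circle in $\ell$ as $e\to e_j^+$.
\item[\rm(ii)] Each orbit in $\Sigma_j$ has a neighbourhood $W$ and a number $\delta>0$ such that every solution which meets $W$ and has a period in $(2\pi-\delta,2\pi]$ lies in $\Sigma_j$.
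\end{itemize}
\end{thm}

The limit circles are orbits of period $\pi$. In Section 6 we slow down the flow slightly along the cylinders and obtain the main result.

\begin{thm}\label{main}
For every $n\ge3$ and $T>0$ there is a Hamiltonian $H$ on $\R^{2n}$ with property $(C)$ such that \eqref{HS} has no solution of minimal period $T$.
\end{thm}

We start from a Hamiltonian which rotates with frequencies $(1,1,\dots,1)$ on one shell and $(2,1,\dots,1)$ on a larger one. After a small perturbation, its $2\pi$-periodic solutions in these shells are the critical points of a function, as in the work of Weinstein \cite{W} and Moser \cite{M}. There are $n$ of them in the first shell, and we prolong each to a cylinder which ends at a doubly covered orbit in the second. That a family of orbits can end in this way is familiar from Alligood, Mallet-Paret and Yorke \cite{AMY,MY}.

The main obstacle is the cylinder $\Sigma_0$. One of its normal frequencies passes through an integer, so (ii) fails. To keep this frequency below the integer we have to decrease the Hessian by an amount of order one. Lemma \ref{chart} shows that along the complex hypersurface $z_1z_3=z_2^3$ there is just enough convexity to do so.

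\section{Period estimate in a rotating frame -- proof of Proposition \ref{yorke}}
\begin{proof}[Proof of Proposition \ref{yorke}]
The function $y(t)=e^{-tA}z(t)$ is $T$-periodic and solves $\dot y=f(y)$. For any $s$, the difference $D=y(\cdot+s)-y$ has zero mean and satisfies $|\dot D|\le L|D|$. Wirtinger's inequality gives
$$
\|D\|_{L^2(0,T)}\le\frac{T}{2\pi}\|\dot D\|_{L^2(0,T)}\le\frac{TL}{2\pi}\|D\|_{L^2(0,T)}.
$$
Hence $D=0$, and $y$ is constant.
\end{proof}

We shall twice need a very small decreasing function.

\begin{lm}\label{small}
Let $a<b$, $C>0$, and let $m$ be positive and continuous on $[a,b)$. There is a smooth $\lambda$ on $[a,\infty)$ which vanishes on $[b,\infty)$ and satisfies
$$
\lambda>0,\qquad \lambda'<-C\lambda,\qquad |\lambda|+|\lambda'|+|\lambda''|\le m\qquad\text{on }[a,b).
$$
It is a sum $\sum\eps_k\lambda^{(k)}$ of smooth functions, each vanishing near $b$, and the positive coefficients $\eps_k$ may be decreased at will.
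\end{lm}
\begin{proof}
Take $b_k\nearrow b$ in $(a,b)$. Put $\lambda^{(k)}(s)=\exp(-(C+1)s-1/(b_k-s))$ for $s<b_k$, and $\lambda^{(k)}(s)=0$ otherwise. Since $m$ is bounded below on each $[a,b_k]$, all sufficiently small $\eps_k$ will do.
\end{proof}

\section{Critical cylinders of the perturbation}
Put
$$
I_j=\tfrac12|z_j|^2,\qquad r=\sum_jI_j,\qquad R=r+I_1,\qquad v=I_1/r,\qquad Z=r-I_1-I_3 .
$$
The Hamiltonians $r$ and $R$ generate the circle actions $S_1:z\mapsto e^{it}z$ and $S_2:z\mapsto(e^{2it}z_1,e^{it}z')$. Let $P_k$ be the quotient of $\C^n\setminus\{0\}$ by $S_k$ and the dilations. Then $P_1=\mathbb{CP}^{n-1}$. The space $P_2$ has one singular point $o$, the image of $\ell$, near which it is $\C^{n-1}/\{\pm1\}$.

Both spaces contain $Y=\{z_1=0\}=\mathbb{CP}^{n-2}$. We denote its normal direction by $\C_1$ and write $y=[z']\in Y$. An $S_k$-invariant function is regarded as a family $F(r,\cdot)$ of functions on $P_k$, and $\partial_r$ is the derivative along rays. The letters $M$ and $\eta$ stand for a large and a small quantity, chosen anew in each step.

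Choose a smooth convex $h$ with $h(r)=r^2$ near $0$, $h'<1$ on $[0,1)$ and $h'=1$ on $[1,\infty)$. Fix $r_-$ with $h'(r_-)=1/2$. Choose a large $\rho>6$ and a smooth $\nu$ such that $\nu=0$ on $[0,4]$, $\nu'>0$ on $(4,\rho)$, $\nu=1$ on $[\rho,\infty)$, and $|r\nu'|,|r^2\nu''|\le1/20$. Set
$$
H_0=h(r)+\nu(r)I_1 .
$$
Its Hessian is positive definite for $z\ne0$, and is at least $1/2$ for $r\ge r_-$. Up to a constant, $H_0=r$ for $1\le r\le4$ and $H_0=R$ for $r\ge\rho$. In this section and the next we construct a function $F$, whose small multiple will be subtracted from $H_0$.

\subsection*{The first shell}
Let $q_0\in Y$ correspond to the $z_3$-axis, and let $q_1,\dots,q_{n-1}$ be further distinct points of $Y$. We call these points \emph{pins}. Fix splittings $T_{q_j}Y=T_j^+\oplus T_j^-$ with $T_0^-=0$ and $\dim T_j^-=2j-2$ for $j\ge1$. A function is \emph{toric at $q_0$} if near the $z_3$-axis it depends only on $r,I_1,Z$.

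A generic positive Hermitian form defines a Morse function on $P_1$ with $n$ critical points, of indices $0,2,\dots,2n-2$ and values $0<c_0<\dots<c_{n-1}$. By the disc theorem \cite{P}, any two finite families of disjoint, equally oriented balls in $P_1$ are related by a diffeomorphism. Together with the Morse lemma, this gives a function $G$ on $P_1$ with the following properties:
\begin{itemize}
\item its only critical points are the pins, and $G(q_j)=c_j$;
\item $G=c_0+v+Z/(r-I_1)$ near $q_0$;
\item for $j\ge1$, its Hessian at $q_j$ is positive definite on $T_j^+$ and negative definite on $T_j^-\oplus\C_1$.
\end{itemize}
Let $b\ge0$ be a function on $Y$ which vanishes exactly at the pins, has nondegenerate minima there, and equals $Z/(r-I_1)$ near $q_0$. For $2\le r\le2\rho+2$ put $g_r=G|_Y-c_0-\eta(r)b$, where $\eta>0$ and $\eta'>0$. We take $\eta$ so small that $g_r>0$ off $q_0$ and the Hessians on $T_j^\pm$ keep their signs. Define
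$$
F^\sharp=c_0+\chi(v)g_r(y)+\sigma(r)v,
$$
where $\chi=1$ near $v=0$ and $\chi=0$ near $v=1$. The smooth function $\sigma$ satisfies
$$
\sigma\le-M,\ \ \sigma'<0\ \text{ on }[2,5],\qquad\quad \sigma\ge M,\ \ \sigma'<0\ \text{ on }[6,2\rho+2].
$$
The function $F^\sharp$ is invariant under both circle actions. For large $M$,
\begin{equation}\label{signs}
\partial_vF^\sharp<0\ \text{ for }r\le5,\qquad\partial_vF^\sharp>0\ \text{ for }r\ge6.
\end{equation}
Moreover, $F^\sharp<G$ off the pins for $r\le3$ if $M$ is large. Indeed, $dG$ vanishes at the pins, so near $Y$ we have $|G-G|_Y(y)|\le C(\sqrt{v\,b(y)}+v)\le\frac12\eta b(y)+C'v$. Away from $Y$ the term $\sigma v$ dominates.

A \emph{switch} on an interval is a smooth function which equals $0$ to the left of it, equals $1$ to the right of it, and has a positive derivative inside. Let $\theta_0$ and $\theta_1$ be switches on $(r_-,2)$ and $(2,3)$. Set
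$$
F=\theta_0(r)G\ \text{ for }r\le2,\qquad F=(1-\theta_1(r))G+\theta_1(r)F^\sharp\ \text{ for }2\le r\le2\rho+2 .
$$
For $2<r\le3$ we have $\partial_rF<0$ off the pins. Hence the critical points of $F$ with $2\le r\le3$ are exactly those lying over the pins. For $j\ge1$ they are nondegenerate critical points of $F(r,\cdot)$.

\subsection*{The second shell}
For $j\ge1$ let $\Gamma_j\subset P_2$ be the path $[\cos\frac{\pi x}2,\ \hat q_j\sin\frac{\pi x}2]$, $0\le x\le1$, where $\hat q_j\in\C^{n-1}$ is a unit vector representing $q_j$. It joins $o$ to $q_j$.

\begin{df}
A family $F(r,\cdot)$ on $P_2$ is \emph{at rest with pins $q_0,\dots,q_m$} on an interval if, on that interval:
\begin{itemize}
\item[$(R_1)$] $\partial_rF\le0$.
\item[$(R_2)$] For $j\le m$, the pin $q_j$ is a critical point of $F(r,\cdot)$ with value $c_j$. The Hessian there is positive definite on $T_j^+\oplus\C_1$ and negative definite on $T_j^-$. Also, $F$ is toric at $q_0$.
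\item[$(R_3)$] $F>c_0$ off $q_0$, and $F>c_j$ on $\Gamma_j\setminus\{q_j\}$ for $1\le j\le m$.
\item[$(R_4)$] All critical points of $F$, as a function of $r$ and the point of $P_2$, lie over $q_0,\dots,q_m$ or $o$.
\end{itemize}
\end{df}

By \eqref{signs} and the choice of $g_r$ and $\sigma$, our $F$ is at rest with all $n$ pins on $[2\rho,2\rho+2]$.

\begin{rem}\label{glue}
Suppose that $F^a$ and $F^b$ are at rest on $[r',r'+1]$ with the same pins, and that $F^b<F^a$ off the pins. If $\theta$ is a switch on this interval, then $(1-\theta)F^a+\theta F^b$ is at rest as well. Conditions $(R_2)$ and $(R_3)$ are convex, and where $0<\theta<1$ the $r$-derivative is strictly negative off the pins.
\end{rem}

\begin{lm}\label{absorb}
Let $F$ be at rest on $[r',r'+1]$ with pins $q_0,\dots,q_m$, where $m\ge1$. Then $F$ can be changed for $r>r'$ and continued to $[r',r'+3]$ so that:
\begin{itemize}
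\item[\rm(i)] it is at rest on $[r'+2,r'+3]$ with pins $q_0,\dots,q_{m-1}$, and $(R_2)$ holds for these pins throughout;
\item[\rm(ii)] apart from these pins and $o$, its critical points form one curve $q_m(r)$, $r'\le r<r^*$. This curve consists of nondegenerate critical points of $F(r,\cdot)$ with value $c_m$, and it moves monotonically along $\Gamma_m$ from $q_m$ to $o$.
\end{itemize}
\end{lm}
\begin{proof}
Put $G^a=F(r'+1,\cdot)$. Extend the parameter $x$ of $\Gamma_m$ slightly beyond $[-1,1]$ and choose a normal frame. This identifies a neighbourhood of $\Gamma_m$ with the quotient by $\pm1$ of a box with coordinates $(x,x_+,x_-)$. We arrange that at $q_m=\pm(1,0,0)$ the directions $(x,x_+)$ span $T_m^+\oplus\C_1$ and the directions $x_-$ span $T_m^-$.

For small $\mu>0$, large $M$ and a sufficiently thin box,
\begin{equation}\label{below}
c_m+\mu\big(2(x^2-1)^2+|x_+|^2\big)-M|x_-|^2<G^a\qquad\text{off }q_m .
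\end{equation}
Near $q_m$ this follows by comparing Hessians, and along the rest of $\Gamma_m$ it follows from $(R_3)$. We also make the box so thin that it misses the other pins and $M|x_-|^2<c_m-c_{m-1}$ on it.

Let $\phi$ be smooth and even, with $\phi=0$ on $[-1,1]$, $\phi'>0$ for $x>1$, and $\phi\le(x^2-1)^2$. Let $\chi_1$ be an even cutoff, supported in the box and equal to $1$ near the segment $\{|x|\le1,\ x_\pm=0\}$. For $0\le s\le2$ put
$$
\Pi_s=c_m+\mu\big(\phi(x)+|x_+|^2\big)-M|x_-|^2+\mu_1\chi_1\cdot(x^2-1+s)^2 .
$$
The sum of the first three terms has no critical point off that segment. So, for small $\mu_1\in(0,\mu)$, the only critical points of $\Pi_s$ are the origin and, when $s<1$, the points $\pm(\sqrt{1-s},0,0)$. The latter are nondegenerate and have value $c_m$. Also $\Pi_s>c_{m-1}$, and $\Pi_0<G^a$ off $q_m$ by \eqref{below}.

Let $B$ be a compact symmetric neighbourhood of $\operatorname{supp}\chi_1$ in the box. Let $\chi_2$ be an even cutoff supported in the box and equal to $1$ near $B$. Choose $b_1\ge0$ on $P_2$ which vanishes exactly on $B$ and at $q_0,\dots,q_{m-1}$. We require it to vanish to fourth order at these pins and to be toric at $q_0$. Define
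$$
F^b=\chi_2\Pi_{s(r)}+(1-\chi_2)G^a-\eta(r)b_1 .
$$
Here $\eta>0$ is small, $\eta'>0$, and $s/2$ is a switch on $(r'+1,r'+2)$.

Where $b_1>0$ we have $\partial_rF^b<0$, and on $B$ we have $F^b=\Pi_{s(r)}$. So the critical points are as stated. For small $\eta$, the family $F^b$ is at rest on $[r',r'+1]$ with the old pins, and on $[r'+2,r'+3]$ with the pins $q_0,\dots,q_{m-1}$. On the first interval $F^b<G^a\le F$ off the pins, and we glue by Remark \ref{glue}.
\end{proof}

We apply Lemma \ref{absorb} for $m=n-1,\dots,1$, beginning with $r'=2\rho+1$. For $j\ge1$, let $\Sigma_j$ be the union of the circles over $q_j$, starting at $r=2$, and over the curve $q_j(r)$. At the end of this process, $F$ is at rest with the single pin $q_0$ on some interval $[r',r'+1]$.

\section{Normal coordinates along the lowest cylinder}
Let $\chi_0$ be a fixed cutoff which vanishes near $0$ and equals $1$ on $[1,\infty)$, and let $s_0>0$ be small. Let $N$ be the zero set of $p=z_1z_3-z_2^3$, with the following change: in a narrow cone about the $z_3$-axis the term $z_2^3$ is multiplied by $\chi_0(|z_2|/(s_0|z_3|))$. We use $N$ only near the $S_2$-orbits of the rays through the points
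$$
(\chi_0(s/s_0)s^3,\ s,\ 1,\ 0,\dots,0),\qquad0\le s<\infty,
$$
and near their limit $\ell\setminus\{0\}$. There $N$ is an $S_2$-invariant smooth submanifold. It coincides with $\{z_1=0\}$ near the $z_3$-axis. It is complex except where $0<\chi_0<1$, and in that region its tangent spaces are $O(s_0^2)$-close to $\{z_1=0\}$. In particular, $N$ is symplectic.

Write $\tau=R|_N$. Near $\ell$, coordinates on $N/S_2$ are given by $\tau$ and the vector $(z_2,z_4,\dots,z_n)\sqrt{\bar z_1/|z_1|}$, which is defined up to sign. Denote this vector by $(x,x')$, where $x$ is the real part of its first entry.

Fix $\tau_1>2r'+2$ and $\tau_*=\tau_1+2$. Let $\Sigma_0$ be the union of the $S_2$-orbits on the levels $\tau\in[2,\tau_*)$ which correspond to a smooth parameter $s=s(\tau)$. We require that $s=0$ for $\tau\le\tau_1+1$ and that $x^2=\tau_*-\tau$ near $\tau_*$. Then $\overline{\Sigma}_0=\Sigma_0\cup\beta$, where $\beta$ is a circle in $\ell$.

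\begin{lm}\label{chart}
For small $s_0$, a neighbourhood of $\overline\Sigma_0$ in $\C^n$ can be identified symplectically with a neighbourhood of $\overline\Sigma_0\times\{0\}$ in $N\times\C$, by a map which is the identity on $N$. Denoting the coordinates by $(u,\xi)$ and putting $K=|\xi|^2/2$ and $\tau=\tau(u)$, we have:
\begin{itemize}
\item[\rm(i)] $R=\tau+K$. Near $\Sigma_0\cap\{\tau\le\tau_1\}$ we have $K=I_1$, $\tau=r$ and $Z=Z(u)$.
\item[\rm(ii)] The Euclidean Hessian $\nabla^2\tau$ is positive definite at the points of $\Sigma_0$.
\item[\rm(iii)] $\nabla^2\tau\ge-CK$ near $\beta$.
\end{itemize}
\end{lm}
\begin{proof}
The function $p$ has weight $3$ under $S_2$. The function $z_3^2+z_1$ has weight $2$ and does not vanish on $\overline\Sigma_0$. Assign to $\xi\in\C$ the vector in the symplectic normal space of $N$ on which $dp=\varrho(u)(u_3^2+u_1)\xi$, where $\varrho>0$ is chosen to make the assignment symplectic. This trivializes the normal bundle, with $S_2$ acting on $\xi$ with weight $1$. Near the $z_3$-axis the trivialization is the differential of the symplectic map
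$$
(u,\xi)\mapsto\Big(\xi\frac{u_3}{|u_3|},\ u_2,\ u_3\sqrt{1-|\xi|^2/|u_3|^2},\ u_4,\dots,u_n\Big).
$$
Extend this map to an equivariant tubular neighbourhood with the given differential. The pulled back form agrees with the product form along $N$. The equivariant Moser argument \cite[\S22]{GS} makes the two forms equal. It does so by a correction which is tangent to the identity along $N$ and is the identity where the forms already coincide. Comparing moment maps gives (i).

At the points of $N$ we have $\nabla^2K=|d\xi|^2$. Where $N$ is complex, this is the squared length of the normal component of a vector. Thus
$$
\nabla^2\tau(w,w)=|w_{\rm tangent}|^2+|w_1|^2 .
$$
The first coordinate of the normal vector $\overline{dp}$ is $\bar z_3$, which is nonzero on $\Sigma_0$. So this form is positive definite. Where $N$ is not complex, $|d\xi|^2$ is close to $|dz_1|^2$, and $\nabla^2\tau$ is close to the identity. This proves (ii).

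Let $d$ be the Euclidean distance to $N$. Near $\beta$ we have $d^2/2=K+K_3(u,\xi)+O(|\xi|^4)$, where $K_3$ is an invariant cubic form in $\xi$. A cubic form has zero average under rotations of $\xi$. Hence $K_3$ is the Poisson bracket of $K$ with another invariant cubic form. Cut this form off near $\beta$ by an invariant function of $u$, and compose the chart with its time-one map, with the appropriate sign. This step of the Birkhoff normal form preserves (i) and (ii) and removes $K_3$ near $\beta$. Now
$$
\tau=I_1+\tfrac12\big(|z|^2-d^2\big)+O(|\xi|^4).
$$
The function $|z|^2-d^2=\sup_{a\in N}(2a\cdot z-|a|^2)$ is convex, as Asplund \cite{A} observed. The smooth remainder has Hessian $O(|\xi|^2)$. This proves (iii).
\end{proof}

Choose an invariant function $\Delta\ge0$ on $N$, near $\overline\Sigma_0\cap\{\tau\ge2\}$, whose zero set in $\{\tau\ge2\}$ is $\overline\Sigma_0$ and whose Hessian is nondegenerate transversally to $\Sigma_0$. Using a partition of unity, we arrange that
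$$
\Delta=Z\ \text{ for }\tau\le\tau_1,\qquad\Delta=(x^2+\tau-\tau_*)^2+|x'|^2\ \text{ near }\beta .
$$
In a small neighbourhood of $\overline\Sigma_0$ we then have
\begin{equation}\label{indep}
d\Delta\wedge d\tau\ne0\qquad\text{off }\Sigma_0\cup\ell .
\end{equation}
We regard $\Delta$ as a function of $(u,\xi)$ which is independent of $\xi$.

Fix $\tau_1<\tau_2<\tau_3<\tau_*$, with $\tau_3$ so close to $\tau_*$ that Lemma \ref{chart}(iii) holds near $\overline\Sigma_0\cap\{\tau\ge\tau_3\}$. Let $1-\mu(\tau)$ be a switch on $(\tau_2,\tau_3)$, and let $R_\infty=\tau_*+1$. Take an $S_2$-invariant function $E$ on $\{r\ge r'\}$ which is positive off $\overline\Sigma_0$ and satisfies
$$
E=\Delta^2+\mu(\tau)\Delta+K\ \text{ near }\overline\Sigma_0,\qquad E=1\ \text{ for }R\ge R_\infty .
$$
Put $F^b=c_0+\eta e^{-MR}E$.

\begin{lm}\label{last}
For large $M$, the critical points of $F^b$ off $\ell$ are exactly the points of $\Sigma_0$ with $r\ge r'$.
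\end{lm}
\begin{proof}
At a critical point $dE=ME\,dR$. For large $M$ this is possible only in a prescribed small neighbourhood of $\overline\Sigma_0$. There we restrict the equation to the directions of $N$. By \eqref{indep} we get $u\in\Sigma_0\cup\ell$.

If $u\in\Sigma_0$, the restricted equation reads $ME\,d\tau=0$, so $K=0$. If $u\in\ell$ and $K>0$, the $\xi$-direction gives $ME=1$. The restricted equation then gives $d(\Delta^2)=d\tau$, which is impossible near $\beta$.
\end{proof}

On $[r',r'+1]$ the function $E$ has a nondegenerate zero at $q_0$, so $|\partial_rE|\le CE$. Hence $F^b$ is at rest there for large $M$, and $F^b<F$ off $q_0$ for small $\eta$. We glue by Remark \ref{glue} and set $F=F^b$ for $r\ge r'+1$.

This completes the definition of $F\in C^\infty(\C^n)$. Its first and second derivatives are bounded. It is $S_1$-invariant for $r\le2\rho+1$ and $S_2$-invariant for $r\ge3$. Near $\overline\Sigma_0$ it is a smooth function of $(\tau,\Delta,K)$.

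\section{Resonant decomposition -- proof of Theorem \ref{cyl}}
Let $h_\infty$ be smooth, convex and nondecreasing, with $h_\infty(R)=0$ for $R\le R_\infty$ and $h_\infty(R)=R^2$ for large $R$. For small $\eps>0$ the Hamiltonian
$$
H_1=H_0+h_\infty(R)-\eps F
$$
satisfies $(H_1)$--$(H_3)$ and has a positive definite Hessian for $z\ne0$.

\begin{prop}\label{first}
For small $\eps$, the solutions of $H_1$ with minimal period $2\pi$ fill $\Sigma_0,\dots,\Sigma_{n-1}$. All other $2\pi$-periodic solutions lie in $\ell$ or in $\{R\ge R_\infty\}$. Assertion {\rm(i)} of Theorem \ref{cyl} holds. Assertion {\rm(ii)} holds for $j\ge1$, and also for the orbit of $\Sigma_0$ with $r=2$.
\end{prop}
\begin{proof}
Let $z$ be a nonconstant $2\pi$-periodic solution. We distinguish four regions.

\emph{The region $r\le3$.} Here $r$ is conserved. If $r\le r_-$, the solution rotates with frequency $h'(r)\in(0,1)$, which is impossible. Otherwise apply Proposition \ref{yorke} with $A=i$ and $f=(h'(r)-1)iz-\eps i\nabla F$. The number $h'(r)\in[1/2,1]$ is constant along $z$, so the Lipschitz constant is less than $1$. We obtain $d(r-H_1)=0$ along $z$. For $r<2$ this is impossible, because $\partial_r(r-H_1)=1-h'+\eps\theta_0'G>0$. For $2\le r\le3$ it means that $dF=0$, so $z$ lies over a pin.

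\emph{The region $3\le r\le2\rho$.} Here $F=F^\sharp$, and both $r$ and $I_1$ are conserved. Apply Proposition \ref{yorke} to
$$
\dot z'=iz'+i\nu'(r)I_1z'-\eps i\nabla_{z'}F,
$$
where $\nu'(r)I_1\le1/20$ is constant. We get $\nabla_{z'}(H_1-r)=0$. The remaining coordinate solves $\dot z_1=i\omega z_1$ with constant $\omega=\partial H_1/\partial I_1$.

Suppose that $z'\ne0$. Then $H_1-r$ is stationary under dilations of $z'$, so $\omega$ can be computed at fixed $r$ and $y$:
\begin{equation}\label{omega}
\omega=1+\nu(r)-\frac{\eps}{r}\,\partial_vF\in(1,2).
\end{equation}
The inclusion follows from \eqref{signs} and $0<\nu(5)<\nu(6)<1$. Thus $z_1=0$. Since $\partial_rg_r<0$ off the pins, $z$ lies over a pin. If instead $z'=0$, then $\omega=1+\nu+r\nu'-\eps\sigma'>1$, so the minimal period is at most $\pi$.

\emph{The region $r\ge2\rho$, $R\le R_\infty$.} Here $R$ is conserved, so the solution stays in $\{r\ge\rho\}$, where $H_1=R-\eps F+\mathrm{const}$. By Proposition \ref{yorke}, $z$ is an $S_2$-orbit of critical points of $F$. It therefore lies in some $\Sigma_j$, or in $\ell$, where its period is $\pi$.

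\emph{The region $R\ge R_\infty$.} Here $H_1=k(R)$ with $k'>1$. All frequencies exceed $1$ and are equal to $k'$ or $2k'$. Hence no solution has minimal period $2\pi$.

Conversely, the circles of $\Sigma_j$ are solutions of minimal period $2\pi$. On $\Sigma_j$ the energy is $R$ plus a constant, and $R$ increases strictly along the cylinder. This gives (i).

To prove (ii), consider a solution of period $T'\le2\pi$ near an orbit of $\Sigma_j$, with $T'$ close to $2\pi$. In the second region, $\partial H_1/\partial I_1$ stays in a compact subset of $(1,2)$ by \eqref{omega}, so $z_1=0$. In every region, Proposition \ref{yorke} with $A$ rescaled by $2\pi/T'$ now gives $dH_1=(2\pi/T')\,dJ$. Here $J=r$ in the first region, $J=r$ on $\{z_1=0\}$ in the second, and $J=R$ in the third.

Thus the solution is a critical circle of $F$ on a level of $J$. In the cases claimed, these critical circles are nondegenerate. So the solution belongs to $\Sigma_j$ or to its prolongation into $r<2$. On the prolongation the period exceeds $2\pi$, which is excluded.
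\end{proof}

It remains to obtain (ii) along $\Sigma_0$. On a neighbourhood $\mathcal U=\{\tau\ge2,\ \Delta\le\delta_0,\ K\le\delta_0\}$ of $\overline\Sigma_0$ we have
$$
H_1=\tau+\Xi(\tau,\Delta,K),\qquad\Xi=\nu(\tau)K-\eps F+\mathrm{const}.
$$
Put $a(\tau)=\Xi_K(\tau,0,0)$. We record four consequences of the construction, valid for small $\eps$ and $\delta_0$.
\begin{itemize}
\item[(a)] $\Xi(\tau,0,0)$ is constant. On $\mathcal U$ we have $-1/2<\Xi_K<1$. Also $\Xi_\Delta<0$ for $\tau\le\tau_2$, and $\mathcal U\cap\{\tau\le\tau_2\}$ misses $\ell$.
\item[(b)] For $\tau\le3$ we have $\Xi(\tau,0,K)=a(\tau)K+\mathrm{const}$, where $a=-\eps(1-\theta_1+\theta_1\sigma)/\tau$. So $a$ has exactly one zero $\tau_0$ in $[2,3]$, and $a'(\tau_0)>0$.
\item[(c)] $a>0$ for $\tau>\tau_0$, by \eqref{omega} and because $a=1-O(\eps)$ for $\tau\ge2\rho$.
\item[(d)] For $\tau\ge\tau_1$ we have $\Xi=K-\eps\eta e^{-M(\tau+K)}(\Delta^2+\mu\Delta+K)+\mathrm{const}$.
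\end{itemize}
In (a), the bound $\Xi_K<1$ comes from \eqref{omega} and $(R_2)$.

Choose $2<\alpha_0<\tau_0<\alpha_1<3$ with $a'>0$ on $[\alpha_0,\alpha_1]$. Choose a smooth $\lambda_0\ge-a$ of size $O(\eps)$ such that
$$
\lambda_0=-a\ \text{ for }\tau\le\alpha_0,\qquad\lambda_0'<0\ \text{ on }[\alpha_0,\alpha_1),\qquad\lambda_0=0\ \text{ for }\tau\ge\alpha_1 .
$$
Let $\zeta$ be a switch on $(\tau_1,\tau_2)$, and put $\kappa^\circ=a+\lambda_0-\zeta\Delta\ge0$.

For small $\delta>0$ choose a smooth $\psi(K)$, supported in $[0,\delta]$ and concave on the initial interval where $\psi'>0$, such that on $[0,\delta]$
\begin{equation}\label{psi}
\psi'(0)=1,\quad0\le\psi\le K,\quad\psi'\ge-\delta,\quad K\le\delta(1-\psi'_+),\quad K\psi''\le\delta(1-\psi').
\end{equation}
Here $\psi'_+=\max(\psi',0)$. Such a function is given by $\psi(0)=0$ and $\psi'(K)=\psi_1(K/\delta')-c\,\psi_2(K/\delta)$. The function $\psi_1$ decreases from $1$ to $0$ on $[0,1]$, vanishes afterwards, and has $\psi_1'(0)<0$. The function $\psi_2\ge0$ is a bump in $(1/2,1)$. The constant $c$ makes the integral of $\psi'$ vanish, and $\delta'$ is sufficiently small.

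Finally, let $\chi_3(\Delta)$ be a cutoff which equals $1$ near $0$ and is supported in $[0,\delta_0)$. Define
$$
H_2=H_1-\chi_3(\Delta)\,\kappa^\circ\,\psi(K).
$$
The parameters are fixed in the order $\eps,\chi_3,\delta$.

\begin{prop}\label{convex}
For a suitable choice of the parameters, $\nabla^2H_2$ is positive definite off $\{0\}\cup\beta$.
\end{prop}
\begin{proof}
First let $\tau\ge\tau_3$, and consider the function $H_1-\kappa^\circ\psi$ without the cutoff, for $K\le\delta$. By (d),
$$
\Xi=aK+\Delta^2\Xi_1+K^2\Xi_2+\mathrm{const},
$$
where $\Xi_1$, $\Xi_2$ and $1-a$ are $O(\eps)$ in $C^2$. We have $\kappa^\circ=a-\Delta\ge1/2$. Put
$$
s=a-\kappa^\circ\psi'=\Delta+\kappa^\circ(1-\psi').
$$
Then $s\in[0,1]$ once $\delta\le1-a$. Using $|\nabla\Delta|^2\le C\Delta$, $|\nabla K|^2\le CK$ and \eqref{psi}, we obtain
$$
\nabla^2(H_1-\kappa^\circ\psi)\ge\nabla^2\tau+s\nabla^2K-C\Big(\sqrt{K\Delta}+K+\eps\Delta+(\sqrt K+\delta)(1-\psi')\Big),
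$$
with $C$ independent of $\eps$ and $\delta$. Lemma \ref{chart}(iii) gives
$$
\nabla^2\tau+s\nabla^2K=(1-s)\nabla^2\tau+s\nabla^2R\ge s-CK .
$$
Since $K\le\delta(1-\psi')$, it follows that, for small $\eps$ and $\delta$,
\begin{equation}\label{margin}
\nabla^2(H_1-\kappa^\circ\psi)\ge\tfrac12\Delta+\tfrac14(1-\psi') .
\end{equation}
The right side is positive off $\overline\Sigma_0$. On $\Sigma_0\cap\{\tau\ge\tau_3\}$ the Hessian equals $\nabla^2\tau$, which is positive definite by Lemma \ref{chart}(ii). This proves the assertion in a neighbourhood of $\beta$ which does not depend on $\delta$.

At the points of $N$ the Hessian above is $\nabla^2H_1-\kappa^\circ\nabla^2K$, which does not depend on $\psi$. On the compact set $\Sigma_0\cap\{\tau\le\tau_3\}$ this form equals $\nabla^2\tau+O(\eps)$, so it is positive definite for small $\eps$. In view of \eqref{margin}, we can therefore choose $\chi_3$ so that it is positive definite on $(N\cap\operatorname{supp}\chi_3)\setminus\beta$.

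Outside the above neighbourhood of $\beta$, \eqref{psi} gives
$$
\nabla^2H_2\ge\nabla^2H_1-\chi_3\kappa^\circ\psi'_+\nabla^2K-O(\sqrt\delta).
$$
Up to $O(\sqrt\delta)$, this is a convex combination of the forms $\nabla^2H_1$ and $\nabla^2H_1-\kappa^\circ\nabla^2K$ at the point $(u,0)$. Both are uniformly positive definite there. A small $\delta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cyl}]
Take a function from Lemma \ref{small} on $[\alpha_0,\tau_*)$. Multiply it by a switch on $(\alpha_0,\tau_0)$, and call the result $\lambda_1$. Put $\lambda=\lambda_0+\lambda_1$ and
$$
H=H_2-\chi_3(\Delta)\lambda_1(\tau)\psi(K).
$$
The circle $\beta$ lies on the level $\tau=\tau_*$. So, by Proposition \ref{convex}, the function $m$ in Lemma \ref{small} can be chosen so that $H$ has property $(C)$. We also require that $\lambda'<0$ on $[\alpha_0,\tau_*)$. Further smallness conditions on $\lambda_1$, and the constant $C$ of Lemma \ref{small}, are specified below.

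On $\mathcal U$ we have $H=\tau+\widetilde\Xi(\tau,\Delta,K)$, where
$$
\widetilde\Xi=\Xi-\kappa\psi,\qquad\kappa=\chi_3(\Delta)\,(a+\lambda-\zeta\Delta).
$$
The functions $\tau,\Delta,K$ are conserved. Writing $X_\tau$ and $X_\Delta$ for the Hamiltonian vector fields on $N$, the equations are
$$
\dot u=(1+\widetilde\Xi_\tau)X_\tau+\widetilde\Xi_\Delta X_\Delta,\qquad\dot\xi=i\widetilde\Xi_K\,\xi .
$$
The coefficients are constant along solutions, and $X_\tau$ generates the linear action $S_2$. Solutions with $K=0$, and solutions which miss the support of $\kappa\psi$, are solutions of $H_1$.

Suppose that a $2\pi$-periodic solution lies in that support and has $K>0$. Then $\widetilde\Xi_\tau$ and $\widetilde\Xi_\Delta$ are small. Moreover $|\widetilde\Xi_K|<1$, by (a) and \eqref{psi}. Proposition \ref{yorke} for $u$, together with the equation for $\xi$, gives
\begin{equation}\label{crit}
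\widetilde\Xi_\tau\,d\tau+\widetilde\Xi_\Delta\,d\Delta=0,\qquad\widetilde\Xi_K=0 .
\end{equation}
If $\tau\le\tau_2$, then $\widetilde\Xi_\Delta<0$ for small $\delta$. Hence \eqref{indep} gives $\Delta=0$ and $\widetilde\Xi_\tau=0$. We now derive a contradiction in each of two ranges of $\tau$.

\emph{The range $\alpha_0\le\tau\le\alpha_1$.} By (b),
$$
\widetilde\Xi_\tau=a'(K-\psi)-\lambda'\psi>0,
$$
which contradicts \eqref{crit}.

\emph{The range $\tau\ge\alpha_1$.} Here $a$ is bounded below by a positive constant, and either $\Delta=0$ or $\tau\ge\tau_2$. In both cases $\Xi_K\ge a-\Delta/2-CK$ and $\kappa\le a+\lambda-\Delta$. By \eqref{psi}, for small $\delta$ and some $c>0$,
$$
0=\widetilde\Xi_K\ge\tfrac12\Delta-\lambda+c\,(1-\psi'_+).
$$
Consequently
$$
\Delta+K+(1-\psi'_+)\le C\lambda .
$$
In particular $\lambda>0$, so $\tau<\tau_*$. The constants here and below do not depend on $\lambda_1$.

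On $\ell$ we have $\Delta=(\tau_*-\tau)^2$. For small $\lambda_1$ we therefore have $u\notin\ell$, and \eqref{crit} gives $\widetilde\Xi_\tau=0$. For small $\lambda_1$ we also have $\chi_3=1$ near the solution and $\psi'\ge1/2$. The concavity of $\psi$ then yields
$$
\psi\ge K/2,\qquad0\le K-\psi\le K(1-\psi')\le C\lambda K .
$$
Finally, $\Xi_\tau(\tau,\Delta,0)\ge0$. This follows from (a) if $\Delta=0$, and from (d) if $\tau\ge\tau_2$. Since $\zeta'\Delta=0$ in both cases,
$$
\widetilde\Xi_\tau\ge a'(K-\psi)-CK(\Delta+K)-\lambda'\psi\ge\big(-\tfrac12\lambda'-C'\lambda\big)K .
$$
This is positive if the constant in Lemma \ref{small} exceeds $2C'$, which is again a contradiction.

Thus $H$ and $H_1$ have the same $2\pi$-periodic solutions. They coincide near $\Sigma_j$ for $j\ge1$, and near the first orbit of $\Sigma_0$. By Proposition \ref{first}, only (ii) for the other orbits of $\Sigma_0$ remains to be checked.

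On such an orbit $\widetilde\Xi_K=-\lambda\in(-1,0)$. Hence every nearby solution with a period $T'$ close to $2\pi$ has $\xi=0$. Proposition \ref{yorke} then gives
$$
(1+\Xi_\tau-2\pi/T')\,d\tau+\Xi_\Delta\,d\Delta=0 .
$$
By (a) and (d), $\Xi_\Delta<0$ when $K=0<\Delta$. So \eqref{indep} forces $\Delta=0$, and the solution lies in $\Sigma_0$.
\end{proof}

\section{Application to the minimal period problem -- proof of Theorem \ref{main}}
\begin{proof}[Proof of Theorem \ref{main}]
Multiplying $H$ by a constant rescales all periods, so we may take $T=2\pi$. We start from the Hamiltonian of Theorem \ref{cyl} and remove its cylinders one at a time.

Let $\Sigma$ be one of them, with energies $[e^-,e^+)$. By (i) and (ii) there are an open set $U$ with $\Sigma\subset U\subset\{e^--1<H<e^+\}$ and a positive continuous function $\delta$ on $[e^--1,e^+)$ such that:
\begin{itemize}
\item $\overline U\cap\{H=e^+\}$ is the limit circle of $\Sigma$;
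\item $\overline U\cap\{H<e^+\}$ misses $\ell$ and contains no $2\pi$-periodic points outside $\Sigma$;
\item no solution of energy $e$ which meets $U$ has a period in $(2\pi-\delta(e),2\pi)$.
\end{itemize}
Let $\chi$ be smooth on $\{H<e^+\}$, supported in $U$, and equal to $1$ on an open neighbourhood $U_1$ of $\Sigma$. Let $U_2$ be a smaller open neighbourhood of $\Sigma$, whose trajectories stay in $U_1$ for $0\le t\le2\pi$. With $\lambda=\sum\eps_k\lambda^{(k)}$ from Lemma \ref{small} on $[e^--1,e^+)$, put
$$
\widetilde H=H+\chi\cdot\lambda(H).
$$
Each term $\chi\lambda^{(k)}(H)$ is smooth and has compact support disjoint from $\ell$. For small $\eps_k$ the series therefore converges in $C^\infty$, and $\widetilde H$ has property $(C)$.

A solution of $\widetilde H$ which starts in $U_2$, on the level $H=e$, is a solution of $H$ traversed with speed $1+\lambda'(e)<1$. If it were $2\pi$-periodic, $H$ would have a solution of period $2\pi(1+\lambda'(e))$ meeting $U$. This is excluded once $2\pi|\lambda'|<\delta$.

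On $\operatorname{supp}\chi\setminus U_2$ the time-$2\pi$ map of $H$ has no fixed point. Its displacement is thus bounded below on each compact part $\{H\le e\}$, $e<e^+$, of this set. Solutions of $\widetilde H$ stay on the levels of $\widetilde H$, so they only feel the values of $\lambda$ and $\lambda'$ near their initial energy. If the function $m$ of Lemma \ref{small} is small enough, the time-$2\pi$ map of $\widetilde H$ has no fixed point on this set either.

Hence no $2\pi$-periodic solution of $\widetilde H$ meets $\operatorname{supp}\chi\cap\{H<e^+\}$. All other solutions are solutions of $H$. So $\Sigma$ has disappeared, no new $2\pi$-periodic solution has been created, and the Hamiltonian is unchanged near the remaining cylinders. After $n$ steps no solution of minimal period $2\pi$ is left.
\end{proof}

\begin{rem}
The circle $\beta$ is a solution of minimal period $T/2$. Along it the Hessian vanishes in the fixed direction $z_3$, so its time average is singular. This is the situation left out by the hypothesis of Dong and Long \cite{DL}. Theorem \ref{main} also shows that the bound $T/(2n)$ of \cite{FKW} cannot be improved to $T$ when $n\ge3$, and that evenness cannot be omitted from the theorem of \cite{Z1}. The hypersurface $N$ needs three complex coordinates, and our construction says nothing about $n\le2$.
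\end{rem}

\end{document}
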